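\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4}
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{corol}[defi]{Corollary}
\newtheorem{examp}[defi]{Example}
\newenvironment{prf}{\noindent\textbf{Proof:}\;}{\hfill$\square$\par\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\awid}{awid}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{A strongly exponential lower bound for monotone circuits, with applications to CNF representations of XOR constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a constant factor in the exponent, how large a CNF-representation of a system of XOR-constraints must be if unit-clause propagation is to detect every inconsistent partial assignment. Gwynne and Kullmann proved a super-polynomial lower bound, and later work on monotone circuits yields $2^{\ell^{\Omega(1)}}$ for systems of length $\ell$. We give explicit systems, with at most three variables per equation, which need size $2^{\Omega(\ell)}$. This matches the known upper bound.

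The result rests on a general theorem: monotone circuits of size $2^{o(k)}$ can not accept a sufficiently sparse $k$-wise independent distribution while rejecting a $k$-wise uniform one. We obtain a monotone function of $n$ variables, computable in polynomial time, whose monotone circuit complexity is $2^{\Omega(n)}$. The best previous exponent for an explicit function was about $n^{1/2}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A SAT solver sees a constraint only through the clauses representing it, and its basic means of inference is unit-clause propagation. So one asks for representations in which propagation refutes every partial assignment inconsistent with the constraint (``UR-representations''), or even finds all forced values (``GAC-representations''). Auxiliary variables may be used freely.

Gwynne and Kullmann \cite{GK} studied this task for systems $F$ of XOR-constraints, that is, of linear equations over $\ZZ_2$. Their main theorem \cite[Theorem 11.2]{GK} excludes UR-representations of size polynomial in the length $\ell(F)$, by a bound of the form $N^{\Omega(\log N)}$. They also showed that $m$ equations always have a GAC-representation of size $2^m \cdot \ell(F)^{O(1)}$, and they asked for sharp bounds \cite[Subsection 14.1]{GK}.

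In this report we show that their upper bound is optimal up to a constant factor in the exponent. We construct in polynomial time systems $F_n$ of length $O(n)$ such that every UR-representation of $F_n$ has size $2^{\Omega(n)}$. If resolution of asymmetric width $t$ is allowed in place of propagation, then the bound is $2^{\Omega(n/t)}$.

Propagation can be simulated by monotone circuits, and we prove the bound for that model. So we also get a ``strongly exponential'' lower bound $2^{\Omega(n)}$ on the monotone circuit size of an explicit function of $O(n)$ variables.

\subsection{The idea for the lower bound}
\label{sec:idea}

From $F_n$ we get two distributions on $\{0,1\}^n$, both $k$-wise independent for $k = \Omega(n)$. The first is sparse and consists of inconsistent partial assignments. The second has density $1/2$ and consists of consistent ones. A monotone circuit has to accept the first and reject the second.

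Suppose for a moment that both were product distributions. Then we could couple a sparse vector $x$ and a dense vector $w$ with $x \le w$. Call $\Pr(x \in X, w \in Y)$ the ``overlap'' of the sets $X, Y$. The points accepted and the points rejected by a gate of a monotone circuit would have overlap zero. For $k$-wise independent distributions there is a low-degree substitute for the overlap. It is $2^{-\Omega(k)}$ at the inputs of the circuit, and at least a positive constant at the output. At each gate it can double, which gives only a bound on the depth.

To bound the size we undo the doubling, by discarding an exponentially small set of points at each gate. In the product case this works as follows. Put a third vector $Z$ between $x$ and $w$, and assume the overlap is $\ve$. Then the values of $Z$ can be split into two parts, the first rarely lying above a point of $X$, and the second rarely lying below a point of $Y$. After removing measure $\ve^{1/4}$ from $X$ and $Y$, ``rarely'' means probability at most $\ve^{1/4}$ for each remaining point. Now draw $31$ independent copies of $Z$ between $x$ and $w$. At least $16$ of them fall into the same part. By hypercontractivity, for $x \in X$ and $w \in Y$ this has probability $O(\ve^2)$. So the overlap has dropped from $\ve$ to $O(\ve^2)$.

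The main work is to run this argument under $k$-wise independence only. This is possible since the intermediate vectors remain truly random, and all functions of $x$ or $w$ which occur are close to polynomials of low degree.

\subsection{Related work}
\label{sec:related}

The lower bound of \cite{GK} combines \cite{BGW} with the simulation of propagation by monotone circuits from \cite{BKNW}. G\"o\"os et al \cite{GKRS}, using the lifting theorem of \cite{GGKS}, proved the bound $2^{n^{\Omega(1)}}$ for monotone circuits deciding XOR-satisfiability. Via the reduction in \cite{GK} this gives $2^{\ell(F)^{\Omega(1)}}$ for UR-representations. Another route is the odd factor function, which needs size $2^{v^{1/3-o(1)}}$ on graphs with $v$ vertices \cite{CGRSS}. For perfect matching Rao \cite{Rao} obtained $2^{\Omega(\sqrt v)}$.

In terms of the number $n$ of inputs, the best exponents known to us are about $n^{1/3}$ for a function in NC \cite{CFMSY1}, and about $n^{1/2}$ for a function in NP \cite{CKR}. The recent paper \cite{CFMSY2} lists both exponent $n^{1/2}$ in P and exponent $\Omega(n)$ in NP as open. Strongly exponential bounds were known for monotone formulas \cite{PR}. Bounded independence was used for monotone lower bounds in \cite{HR,CKR,CFMSY1,CFMSY2}, together with approximation by small DNFs or CNFs, which we do not use.

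Several of our ingredients come from elsewhere. Discarding a few test inputs per gate is the scheme of Razborov \cite{Raz}, in the form of the ``error rows and columns'' of \cite{GGKS}. Our removal theorem is a relative of the removal lemma for Kneser graphs by Friedgut and Regev \cite{FR}; we need polynomial bounds and bounded independence, but we can assume widely separated densities. Replacing a density by its low-degree part is familiar from pseudo-calibration \cite{BHKKMP}. The linear-size codes in Section \ref{sec:systems} follow \cite{IKOS,DI}, and the switches there adapt the relaxation variables of \cite{GK}.

\subsection{Overview on results}

Section \ref{sec:prelim} contains the preliminaries. Section \ref{sec:chain} fixes the coupling. Section \ref{sec:overlap} introduces the overlap and proves the removal theorem (Theorem \ref{thm:removal}), from which Section \ref{sec:circuits} derives the general lower bound (Theorem \ref{thm:kwise}). The systems $F_n$ are constructed in Section \ref{sec:systems}. Section \ref{sec:main} proves the main result, Theorem \ref{thm:main}, and Section \ref{sec:open} concludes. Apart from textbook facts, the lower bounds rely only on the existence of explicit expanders and of linear-size encodable codes.

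\section{Preliminaries}
\label{sec:prelim}

\subsection{Representations}

We use the terminology of \cite{GK}. For a clause-set $F$, the set of its variables is $\var(F)$, and $n(F)$, $c(F)$, $\ell(F)$ count variables, clauses and literal occurrences. The result of applying a partial assignment $\vp$ is $\vp * F$. In an \textbf{XOR-clause-set} each clause $C$ is read as the equation $\bigoplus_{l \in C} l = 0$. A \textbf{CNF-representation} of an XOR-clause-set $F$ is a clause-set $F'$ with $\var(F') \supseteq \var(F)$, whose satisfying assignments, projected to $\var(F)$, are exactly the solutions of $F$.

Let $t \ge 1$. The \textbf{relative asymmetric width} fulfils $\awid^{\var(F)}(F') \le t$ if every unsatisfiable $\vp * F'$, with $\vp$ assigning only variables of $F$, has a resolution refutation in which each step has a parent clause of length at most $t$. The case $t = 1$ defines the \textbf{UR-representations}. All GAC-representations and all forcing representations are UR. Relative hardness or p-hardness at most $t$ implies relative asymmetric width at most $t$; see \cite{GK} for these notions.

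\subsection{Monotone circuits}

Monotone circuits are built from variables and the constants $0,1$ by binary ANDs and ORs, and the size is the number of gates. The next lemma is due to \cite{BKNW} and \cite[Theorem 6.1]{GK} for $t=1$. For larger $t$ we use the closure under input resolution from \cite{Ku}.

\begin{lem}\label{lem:simulation}
Let $F'$ be a CNF-representation of $F$ with $\ell(F') \ge 2$ and $\awid^{\var(F)}(F') \le t$. There is a monotone circuit of size $\ell(F')^{O(t)}$, with one input for each literal over $\var(F)$, which on the set of literals made true by a partial assignment $\vp$ outputs $1$ iff $\vp$ does not extend to a solution of $F$.
\end{lem}
\begin{prf}
Call a clause over $\var(F')$ \emph{short} if its length is at most $t$. There are $\ell(F')^{O(t)}$ short clauses. Given a set $G$ of them, \emph{test} a short clause $C$ as follows. Mark the literals made true by $\vp$ and the complements of the literals of $C$. Then repeatedly mark any literal of a clause of $F' \cup G$ whose other literals all have marked complements. The test succeeds if all literals of some clause of $F' \cup G$ get marked complements.

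The marking is stable after $2n(F')$ rounds. So the test is computed by a monotone circuit of size $\ell(F')^{O(t)}$ in the indicator bits of $\vp$ and $G$. Start with $G = \emptyset$, and repeatedly add all short clauses passing the test, for as many rounds as there are short clauses. Output the bit of the empty clause.

Every added clause follows from $F'$ and $\vp$, so output $1$ is always correct. Conversely, consider a refutation of $\vp * F'$ of asymmetric width at most $t$. We show by induction that each short clause $C$ in it is added. Walk from $C$ up to an axiom, always leaving aside a short parent. These side clauses are added by induction. If in the test for $C$ all literals of a resolvent on the walk have marked complements, then the side clause marks its resolution literal, and so all literals of the other parent have marked complements. Thus this holds for the axiom, and the test succeeds.
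\end{prf}

\subsection{Product spaces}

All random variables take finitely many values, except for the thresholds used to define them. Consider $n$ independent copies $(U_i,V_i)$ of a pair of random variables. We write $U$, $V$ both for a single copy and for the vectors. Every real function $\Psi$ of the vector $U$ has the orthogonal Efron--Stein decomposition $\Psi = \sum_{S \subseteq [n]} \Psi_S$, where $\Psi_S$ depends only on the coordinates in $S$ and has mean zero in each of them. Let $\Psi^{\le d} := \sum_{|S| \le d} \Psi_S$.

A function has \textbf{degree at most $d$} if it is a sum of functions each involving at most $d$ indices $i$. Degrees add under multiplication, and passing from $\Psi(U)$ to $\E[\Psi \mid V]$ does not increase the degree.

We need the following standard form of the Bonami--Beckner inequality (compare \cite[Chapters 9, 10]{OD}). A proof is in Appendix \ref{sec:app}.

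\begin{lem}\label{lem:hyper}
Let $s \ge 2$ and $\rho \ge 0$. Assume that in a single coordinate
\[
\norm{\E[\psi(U) \mid V]}_s \le \frac{\rho}{\sqrt{s-1}}\, \norm{\psi}_2 \quad \text{whenever } \E\,\psi(U) = 0.
\]
Then $\norm{\E[\Psi \mid V]}_s^2 \le \sum_S \rho^{2|S|} \norm{\Psi_S}_2^2$ for all functions $\Psi$ of the vector $U$.
\end{lem}

We say that $U \to V$ is \textbf{$s$-contracting} if the assumption holds with $\rho = 1/2$. In this case, for all $\Psi$ and $d$,
\begin{equation}\label{eq:contract}
\norm{\E[\Psi \mid V]}_s \le \norm{\Psi}_2, \qquad
\norm{\E[\Psi - \Psi^{\le d} \mid V]}_s \le 2^{-d-1} \norm{\Psi}_2 .
\end{equation}

A distribution $\mu$ on $\{0,1\}^n$ is \textbf{$k$-wise independent of density $p$} if any at most $k$ coordinates are independent, each being $1$ with probability $p$. Equivalently, every function of degree at most $k$ has the same expectation under $\mu$ as under the product distribution of density $p$. The orthonormal characters of the latter are $\chi_S(x) = \prod_{i \in S} (x_i - p)/\sqrt{p(1-p)}$.

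\section{A chain of five random vectors}
\label{sec:chain}

In this section we fix the coupling and collect all numerical facts about it. It has two parameters: a small constant $\delta > 0$, and a constant $q > 0$ which is small in terms of $\delta$.

\begin{defi}\label{def:chain}
For $\theta$ uniform in $[0,1]$, let the bits $x \le A \le Z \le B \le w$ be the indicators of
\[
\theta < q, \qquad \theta < \delta^7, \qquad \theta < \delta^4, \qquad \theta < \delta^2, \qquad \theta < 1/2 .
\]
Given $(x,w)$, draw $Z^1, \dots, Z^{31}$ from the conditional distribution of $Z$, independently of each other and of $(A,Z,B)$. Let $M := (A,B,Z^1,\dots,Z^{31})$. Taking $n$ independent copies, we obtain vectors denoted by the same letters.
\end{defi}

The sequence $x, A, Z, B, w$ is a Markov chain. From now on $\E$, $\Pr$ and $\norm{\cdot}_s$ without further indication refer to this probability space.

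\begin{lem}\label{lem:constants}
The constants $\delta$ and $q \le 1/65$ can be chosen such that:
\begin{enumerate}
\item\label{c1} $M \to (x,w)$ is $68$-contracting.
\item\label{c2} $w \to (x,M)$ and $x \to (w,M)$ are $2$-contracting.
\item\label{c3} $x \to A$, $Z \to A$, $w \to B$ and $Z \to B$ are $3$-contracting.
\item\label{c4} For every real function $m$ of the vector $Z$, and all values of $x$ resp.\ $w$,
\begin{align*}
\E\big[\, \E[m \mid x,w]^{32} \bigm| x \,\big] &\le \E\big[\, \E[m \mid A]^2 \bigm| x \,\big]^{16},\\
\E\big[\, \E[m \mid x,w]^{32} \bigm| w \,\big] &\le \E\big[\, \E[m \mid B]^2 \bigm| w \,\big]^{16}.
\end{align*}
\end{enumerate}
\end{lem}
\begin{prf}
Parts \ref{c1} -- \ref{c3} concern a single coordinate. Assume $q \le \delta^7/2$. Below, $O(\cdot)$ hides absolute constants, and $o(1)$ tends to $0$ for $q \to 0$ with $\delta$ fixed. We choose first $\delta$ and then $q$ small enough. Note that $\Pr(M \ne \mathbf{0}) = O(\delta^2)$, and that $\pi := \Pr(M = \one)$ has a positive lower bound independent of $q$.

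Part \ref{c1}. Let $\psi(M)$ have mean $0$ and $2$-norm $1$. Then $|\psi(\one)| \le \pi^{-1/2}$, and by Cauchy--Schwarz
\[
|\psi(\mathbf{0})| \cdot \Pr(M = \mathbf{0}) = |\E[\psi \cdot 1_{M \ne \mathbf{0}}]| = O(\delta).
\]
The function $\E[\psi \mid x,w]$ equals $\psi(\mathbf{0})$ at $(0,0)$, and equals $\psi(\one)$ at $(1,1)$, which has probability $q$. Its mean is $0$, so at $(0,1)$ it is $O(\delta) + o(1)$. Hence its $68$-norm is $O(\delta) + o(1)$.

Part \ref{c2}. The function $\E[2w-1 \mid x,M]$ has mean $0$, is bounded by $1$, and is constant on the event $M = \mathbf{0}$ (which forces $x=0$). So its $2$-norm is $O(\delta)$. The function $\E[x \mid w,M]$ is $q/\pi$ on the event $M = \one$, and $0$ elsewhere. So its variance is at most $q^2/\pi = o(1) \cdot \Var(x)$.

Part \ref{c3}. Two threshold bits of densities $p < p'$ have correlation at most $\sqrt{p/p'}$. A bit of density $p \le 1/2$, normalised to mean $0$ and variance $1$, has $3$-norm at most $p^{-1/6}$. So for $\psi$ of mean $0$ and $2$-norm $1$, the four $3$-norms in question are at most
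\[
o(1), \qquad \delta^{3/2} \delta^{-7/6} = \delta^{1/3}, \qquad \sqrt2\, \delta \cdot \delta^{-1/3}, \qquad \delta \cdot \delta^{-1/3}.
\]

Part \ref{c4}. Condition on the vector $x$. In coordinates with $x_i = 1$ everything is constant, and the other coordinates are independent and identically distributed. In such a coordinate, under the conditional distribution, let $\xi := \E[Z \mid w] - \E Z$, and let $\sigma^2$ be the variance of $\E[Z \mid A]$. Suppose
\begin{equation}\label{eq:xi}
31 \, \norm{\xi}_{32}^2 \le \sigma^2 .
\end{equation}
Then Lemma \ref{lem:hyper} applies to $Z \to w$, with $s = 32$ and $\rho^2 = \sigma^2/\Var(Z)$. Since $Z$ is binary, its right-hand side $\sum_S \rho^{2|S|}\norm{m_S}_2^2$ is exactly the second moment of $\E[m \mid A,x] = \E[m \mid A]$. This is the first inequality. To check \eqref{eq:xi}, note that $|\xi| \le 2\delta^4$. On the other hand $A = 1$ has probability at least $\delta^7/2$ and forces $Z = 1$, whence $\sigma^2 \ge \delta^7/4$. So \eqref{eq:xi} holds for small $\delta$.

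For the second inequality condition on $w$, and consider the coordinates with $w_i = 1$. Now $\xi := \E[Z \mid x] - \E Z$, and $\sigma^2$ is the variance of $\E[Z \mid B]$. Here $\sigma^2 > 0$ does not depend on $q$. The function $\xi$ has mean $0$, is bounded by $1$, and is constant outside an event of probability $2q$. So $\norm{\xi}_{32} = o(1)$, and \eqref{eq:xi} holds again.
\end{prf}

We fix such $\delta$ and $q$. Parts \ref{c1} -- \ref{c4} remain the same when $(x,A)$ and $(w,B)$ are exchanged. We also fix an integer $c$ with $2^c \ge \sqrt{3/q}$. Lemma \ref{lem:hyper} with $V = U$ and $s=4$ gives
\begin{equation}\label{eq:four}
\norm{P}_4 \le 2^{cd} \norm{P}_2
\end{equation}
for every function $P$ of degree at most $d$, either of $x$ or of $w$.

\section{Measuring the overlap of two sets}
\label{sec:overlap}

In this section $\mu$ and $\nu$ are $k$-wise independent distributions on $\{0,1\}^n$, of densities $q$ and $1/2$. Subsection \ref{sec:defov} defines the overlap, and Subsection \ref{sec:removal} shows how to reduce it. We use the parameters
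\[
D := \lfloor k/2 \rfloor, \quad L := \Big\lfloor \frac{k}{4(17c+18)} \Big\rfloor, \quad \ve := 2^{-L}, \quad d_0 := 2L, \quad d := (c+1)d_0,
\]
and assume $k$ large enough that $L \ge 36$. Then
\begin{equation}\label{eq:param}
d_0 + 17 d \le D, \qquad 2^{-d_0} = 2^{c d_0} \, 2^{-d} = \ve^2 .
\end{equation}

\subsection{Definition and basic properties}
\label{sec:defov}

A \textbf{weight on $X \subseteq \{0,1\}^n$} is a function $f: \{0,1\}^n \to [-1,1]$ vanishing outside $X$. With the characters of density $q$, let
\[
f^{\mu} := \sum_{|S| \le D} \E_{\mu}[f \chi_S] \cdot \chi_S .
\]
By orthonormality,
\begin{equation}\label{eq:transfer}
\E[f^{\mu}(x) P(x)] = \E_{\mu}[f P] \qquad \text{for all $P$ of degree at most $D$.}
\end{equation}
In particular $\norm{f^{\mu}}_2^2 = \E_{\mu}[f f^{\mu}] \le \E_{\mu}[(f^{\mu})^2]^{1/2} = \norm{f^{\mu}}_2$, where the last step uses $2D \le k$. So $\norm{f^{\mu}}_2 \le 1$. For a weight $h$ we define $h^{\nu}$ in the same way, as a function of $w$, and it has the same properties. Let
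\[
P_f(A) := \E[f^{\mu}(x) \mid A], \qquad Q_h(B) := \E[h^{\nu}(w) \mid B],
\]
and write $P_X$, $Q_Y$ if $f$, $h$ are the indicator functions $1_X$, $1_Y$.

\begin{defi}\label{def:ov}
The \textbf{overlap} of $X, Y \subseteq \{0,1\}^n$ is
\[
\ov(X,Y) := \sup_{f,h} \; \E\, |P_f(A)\, Q_h(B)|,
\]
where $f$ ranges over the weights on $X$, and $h$ over the weights on $Y$.
\end{defi}

\begin{examp}
If $k \ge 2n$, then $\mu,\nu$ are product distributions, $f^{\mu} = f$, $h^{\nu} = h$, and $\ov(X,Y) = \Pr(x \in X, w \in Y)$. For smaller $k$ the functions $P_X$, $Q_Y$ can take negative values.
\end{examp}

\begin{lem}\label{lem:basic}
The overlap has the following properties.
\begin{enumerate}
\item\label{b1} In each argument it is monotone under inclusion, subadditive under union, and $0$ on the empty set.
\item\label{b2} If for some $i$ all points of $X$ have $i$-th coordinate $1$, and all points of $Y$ have $i$-th coordinate $0$, then $\ov(X,Y) \le \ve$.
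\item\label{b3} $\ov(X,Y) \ge \mu(X)\nu(Y) - 1/8$.
\end{enumerate}
\end{lem}
\begin{prf}
Part \ref{b1} holds since $P_f$ and $Q_h$ are linear in $f$ and $h$.

For Part \ref{b2} write $f^{\mu} = x_i f^{\mu} + (1-x_i) f^{\mu}$. Both summands have $2$-norm at most $1$. Since $(1-x_i)f = 0$, by \eqref{eq:transfer} the second summand is orthogonal to all functions of degree less than $D$. Using \eqref{eq:contract} for $x \to A$, we get $P_f = P' + P''$, where $P'$ vanishes unless $A_i = 1$, $\norm{P'}_2 \le 1$ and $\norm{P''}_2 \le 2^{-D}$. Similarly $Q_h = Q' + Q''$, where $Q'$ vanishes unless $B_i = 0$, and $\norm{Q''}_2 \le 2^{-D}$. From $A_i \le B_i$ follows $P'Q' = 0$. So
\[
\E|P_f Q_h| \le \E|P'' Q_h| + \E|P' Q''| \le 2^{1-D} \le \ve .
\]

For Part \ref{b3}, the Markov property gives $\E[P_X Q_Y] = \E[1_X^{\mu}(x)\, 1_Y^{\nu}(w)]$. The bits $x_i$, $w_i$ have correlation $\rho = \sqrt{q/(1-q)} \le 1/8$. Expand both factors into characters. The empty set contributes $\mu(X)\nu(Y)$, and the other sets contribute in absolute value at most $\rho \norm{1_X^{\mu}}_2 \norm{1_Y^{\nu}}_2 \le \rho$.
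\end{prf}

\subsection{The removal theorem}
\label{sec:removal}

We first treat one side. The lemma turns a bound of order $\ve^{1/2}$ for one copy of $Z$ into a bound of order $\ve^2$ for sixteen copies.

\begin{lem}\label{lem:amplify}
Let $X \subseteq \{0,1\}^n$ and $m: \{0,1\}^n \to [0,1]$ fulfil
\[
\E\big[\,|P_X(A)| \, m(Z)\,\big] \le \sqrt{2\ve},
\]
and let $a := \E[m(Z) \mid x,w]$. Then there is $X' \subseteq X$ with $\mu(X \setminus X') \le 3\ve^{1/4}$ such that
\[
\big|\, \E[ f^{\mu}(x) \, h^{\nu}(w) \, \Gamma \, a^{16} ] \,\big| \le 20 \, \ve^2
\]
for all weights $f$ on $X'$, all weights $h$ on $\{0,1\}^n$, and all $\Gamma = \E[\Psi \mid x,w]$, where $\Psi$ is a function of $(A,B,Z^1,\dots,Z^{15})$ with $|\Psi| \le 1$.

The same holds with $(x,A,\mu,f,P)$ and $(w,B,\nu,h,Q)$ exchanged.
\end{lem}
\begin{prf}
We use only \eqref{eq:four}, \eqref{eq:transfer}, the Markov property and Lemma \ref{lem:constants}. These are invariant under the exchange, so it suffices to prove the first version.

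\smallskip\noindent\emph{Step 1: the set $X'$.} Let $\tilde m := m^{\le d}$, as a function of $Z$, and let
\[
T := \E[m \mid A], \qquad \tilde T := \E[\tilde m \mid A], \qquad N(x) := \E[\tilde T^2 \mid x].
\]
The function $N$ is non-negative on all of $\{0,1\}^n$, and has degree at most $2d \le D$. So by \eqref{eq:transfer}
\[
\E_{\mu}[1_X N] = \E[1_X^{\mu}(x)\, \tilde T^2] = \E[P_X \tilde T^2] \le 2\,\E[\,|P_X|\, T^2] + 2\,\E[\,|P_X| \,(T - \tilde T)^2].
\]
Since $0 \le T \le 1$, we have $\E[|P_X| T^2] \le \E[|P_X| T] = \E[|P_X|\, m(Z)] \le \sqrt{2\ve}$. By H\"older's inequality and Part \ref{c3} of Lemma \ref{lem:constants}, the last expectation in the display is at most $\norm{P_X}_3 \norm{T - \tilde T}_3^2 \le 4^{-d}$. Hence $\E_{\mu}[1_X N] \le 3\sqrt{\ve}$. Let
\[
X' := \{ x \in X : N(x) \le \ve^{1/4} \}.
\]
Markov's inequality gives $\mu(X \setminus X') \le 3\ve^{1/4}$.

\smallskip\noindent\emph{Step 2: truncating $h^{\nu}$.} Let $\tilde h := (h^{\nu})^{\le d_0}$. We have $\Gamma a^{16} = \E[\Psi' \mid x,w]$ for $\Psi' := \Psi \cdot m(Z^{16}) \cdots m(Z^{31})$, which is a function of $M$ bounded by $1$. So replacing $h^{\nu}$ by $\tilde h$ changes the expectation in the assertion by
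\[
\big|\, \E\big[ f^{\mu}(x) \, \Psi' \cdot \E[h^{\nu} - \tilde h \mid x,M] \big] \,\big| \le 2^{-d_0} = \ve^2,
\]
using Cauchy--Schwarz and Part \ref{c2} of Lemma \ref{lem:constants}. Moreover $\norm{\tilde h}_2 \le 1$, and $\norm{\tilde h}_4 \le 2^{c d_0}$ by \eqref{eq:four}.

\smallskip\noindent\emph{Step 3: truncating $\Gamma$ and $a$.} Regard $\Psi$ and $m(Z^1)$ as functions of $M$, and let
\[
\tilde\Gamma := \E[\Psi^{\le d} \mid x,w], \qquad \tilde a := \E[\tilde m(Z^1) \mid x,w] = \E[\tilde m(Z) \mid x,w].
\]
Both have degree at most $d$. By Part \ref{c1} of Lemma \ref{lem:constants}, the $68$-norms of $\Gamma, \tilde\Gamma, a, \tilde a$ are at most $1$, and those of $\Gamma - \tilde\Gamma$ and $a - \tilde a$ are at most $2^{-d}$. Replacing the $17$ factors one by one, H\"older's inequality gives
\[
\norm{\Gamma a^{16} - \tilde\Gamma \tilde a^{16}}_4 \le 17 \cdot 2^{-d}.
\]
So this replacement changes the expectation by at most $\norm{f^{\mu}}_2 \norm{\tilde h}_4 \cdot 17 \cdot 2^{-d} \le 17\ve^2$.

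\smallskip\noindent\emph{Step 4: returning to $\mu$.} What remains is $\E[f^{\mu}\Phi]$ for
\[
\Phi(x) := \E[\, \tilde h\, \tilde\Gamma\, \tilde a^{16} \mid x \,].
\]
The degree of $\Phi$ is at most $d_0 + 17d \le D$, so $\E[f^{\mu}\Phi] = \E_{\mu}[f\Phi]$. Let $J(x) := \E[(\tilde h \tilde\Gamma)^2 \mid x]$. By Cauchy--Schwarz and Part \ref{c4} of Lemma \ref{lem:constants}, applied to $\tilde m$, every single $x \in \{0,1\}^n$ fulfils
\[
|\Phi(x)| \le J(x)^{1/2} \; \E[\tilde a^{32} \mid x]^{1/2} \le J(x)^{1/2} N(x)^8 .
\]
On $X'$ we have $N^8 \le \ve^2$, whence $|\E_{\mu}[f\Phi]| \le \ve^2 \, (\E_{\mu} J)^{1/2}$. Finally $J$ has degree at most $2(d_0+d) \le k$, and $|\Gamma| \le 1$, so
\[
(\E_{\mu} J)^{1/2} = \norm{\tilde h \tilde\Gamma}_2 \le \norm{\tilde h}_2 + \norm{\tilde h}_4 \norm{\Gamma - \tilde\Gamma}_4 \le 1 + \ve^2 \le 2 .
\]
Steps 2 -- 4 together give the bound $(1 + 17 + 2)\,\ve^2$.
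\end{prf}

Now we combine the two sides.

\begin{thm}\label{thm:removal}
If $\ov(X,Y) \le 2\ve$, then there are $X' \subseteq X$ and $Y' \subseteq Y$ with
\[
\mu(X \setminus X') \le 3\ve^{1/4}, \qquad \nu(Y \setminus Y') \le 3\ve^{1/4}, \qquad \ov(X',Y') \le \ve .
\]
\end{thm}
\begin{prf}
Let $P^* := \E[\,|P_X(A)| \mid Z]$ and $Q^* := \E[\,|Q_Y(B)| \mid Z]$. Given $Z$, the vectors $A$ and $B$ are independent, so $\E[P^* Q^*] = \E|P_X Q_Y| \le 2\ve$. Let $m(Z)$ be the indicator of $P^* \le Q^*$. Then
\[
\E[\,|P_X(A)|\, m(Z)] = \E[P^* m] \le \E\sqrt{P^* Q^*} \le \sqrt{2\ve},
\]
and in the same way $\E[\,|Q_Y(B)|\,(1 - m(Z))] \le \sqrt{2\ve}$. Obtain $X'$ from Lemma \ref{lem:amplify} for $X$ and $m$. Obtain $Y'$ from the exchanged version for $Y$ and $1-m$. Let $a := \E[m(Z) \mid x,w]$ and $b := 1-a$.

Consider weights $f$ on $X'$ and $h$ on $Y'$, and let
\[
G := \E[\, \sgn P_f(A) \cdot \sgn Q_h(B) \mid x,w \,].
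\]
By the Markov property and $(a+b)^{31} = 1$,
\[
\E|P_f Q_h| = \E[f^{\mu}(x)\, h^{\nu}(w)\, G] = \sum_{j=0}^{31} \binom{31}{j} \, \E[f^{\mu}(x)\, h^{\nu}(w)\, G\, a^j b^{31-j}].
\]
For $j \ge 16$ we write $G a^j b^{31-j} = \Gamma a^{16}$, where $\Gamma := G a^{j-16} b^{31-j}$. Here $\Gamma = \E[\Psi \mid x,w]$, where $\Psi$ is the product of the two signs and of one factor $m(Z^l)$ or $1 - m(Z^l)$ for each $l = 1,\dots,15$. So Lemma \ref{lem:amplify} bounds the $j$-th expectation by $20\ve^2$. For $j \le 15$ we split off $b^{16}$ instead, and the exchanged version gives the same bound. Altogether $\E|P_f Q_h| \le 20 \cdot 2^{31} \ve^2 \le \ve$, since $L \ge 36$.
\end{prf}

\section{No small monotone circuits separating $k$-wise independent distributions}
\label{sec:circuits}

We now apply the removal theorem once for each gate.

\begin{thm}\label{thm:kwise}
There are constants $q, \gamma > 0$ such that the following holds for all sufficiently large $k$ and all $n$. Let $\mu$ and $\nu$ be $k$-wise independent distributions on $\{0,1\}^n$, of densities $q$ and $1/2$. Then every monotone circuit $\mathcal{C}$ with
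\[
\mu(\mathcal{C} = 1) \ge 3/4 \qquad \text{and} \qquad \nu(\mathcal{C} = 0) \ge 3/4
\]
has at least $2^{\gamma k}$ gates.
\end{thm}
\begin{prf}
We process the gates in topological order, shrinking two sets $X$, $Y$, which initially are $\{0,1\}^n$. For a node $g$ let $X_g := X \cap g^{-1}(1)$ and $Y_g := Y \cap g^{-1}(0)$. We maintain that $\ov(X_g,Y_g) \le \ve$ for all inputs and all processed gates $g$. By Lemma \ref{lem:basic} this holds at the start, and it is preserved when $X$ or $Y$ shrinks.

Consider the next gate $g$. If $g = g' \vee g''$, then $X_g = X_{g'} \cup X_{g''}$ and $Y_g = Y_{g'} \cap Y_{g''}$. If $g = g' \wedge g''$, then $X_g = X_{g'} \cap X_{g''}$ and $Y_g = Y_{g'} \cup Y_{g''}$. In both cases $\ov(X_g,Y_g) \le 2\ve$, by Part \ref{b1} of Lemma \ref{lem:basic}. By Theorem \ref{thm:removal} we restore the invariant, removing from each of $X$, $Y$ measure at most $3\ve^{1/4}$.

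Suppose there are at most $\ve^{-1/4}/12$ gates. Then in total we remove measure at most $1/4$ on each side, and the output $g$ has $\mu(X_g), \nu(Y_g) \ge 1/2$. Part \ref{b3} of Lemma \ref{lem:basic} gives $\ov(X_g,Y_g) \ge 1/8 > \ve$, a contradiction. So there are more than $2^{L/4}/12$ gates, where $L = \Omega(k)$.
\end{prf}

\section{The XOR-clause-sets $F_n$}
\label{sec:systems}

In Subsection \ref{sec:construction} we construct a system which, after a suitable partial assignment, computes a matrix with good distance properties. In Subsection \ref{sec:distributions} we derive the two distributions from that matrix. Throughout, $n$ is large, and
\[
r := \lfloor qn/4 \rfloor, \qquad k := \lfloor \beta n \rfloor,
\]
where the constant $0 < \beta \le 1/16$ is sufficiently small in terms of $q$.

\subsection{The construction}
\label{sec:construction}

We use two known results.
\begin{itemize}
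\item By Spielman \cite{Sp}, there are a constant $\kappa > 0$ and linear maps $K: \ZZ_2^{n+1} \to \ZZ_2^N$ with $N = O(n)$, computed by circuits of $O(n)$ binary XOR-gates, such that $Ky$ has at least $\kappa N$ ones for all $y \ne 0$. Padding with zeros, we may assume that $N$ is a square.
\item For each fixed $\kappa > 0$ and all squares $N$, there is a bipartite graph on $N+N$ vertices with $O(N)$ edges, in which any two sets of at least $\kappa N$ vertices, one on each side, are joined by an edge. Constant powers of the Margulis expanders yield such graphs; see \cite{HLW}.
\end{itemize}
Both objects can be constructed in polynomial time. Reversing all wires of the circuit for $K$ gives a linear-size XOR-circuit for the transpose $K^{\mathrm{t}}$.

\begin{defi}\label{def:Fn}
The XOR-clause-set $F_n$ has the variables $y_0,\dots,y_n$, $u_0,\dots,u_n$, further $v_j$, $s_j$ for $j \in [N]$, and $z_e$, $z_e'$ for the edges $e$ of the graph. It expresses
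\[
v = Ky, \qquad z_e \oplus z'_e = v_j \ \text{ for } e = (i,j), \qquad s_i = \bigoplus_{e = (i,j)} z_e, \qquad u = K^{\mathrm{t}} s .
\]
The first, third and fourth conditions are expressed via linear-size XOR-circuits, with one further variable per gate, and one equation per gate and per output.
\end{defi}

All equations are homogeneous and have at most three variables. So $F_n$ is satisfiable, and $n(F_n)$, $c(F_n)$, $\ell(F_n)$ are $\Theta(n)$.

The pairs $z_e, z_e'$ act as switches. For a set $R$ of edges, let $\vp_R$ be the partial assignment setting
\[
z'_e = 0 \ \ (e \in R), \qquad z_e = 0 \ \ (e \notin R), \qquad y_j = 0 \ \ (j \ge r).
\]
Identify $R$ with its $N \times N$ incidence matrix, and let $\lambda_0, \dots, \lambda_n \in \ZZ_2^r$ be the rows of $K^{\mathrm{t}} R K$, restricted to the first $r$ columns. Each $y = (y_0,\dots,y_{r-1}) \in \ZZ_2^r$ extends to exactly one solution of $F_n$ consistent with $\vp_R$, and this solution has $u_i = \langle \lambda_i, y \rangle$ for all $i$.

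\begin{lem}\label{lem:matrix}
There is $R$ such that:
\begin{enumerate}
\item\label{m1} Any $k+1$ of the vectors $\lambda_0, \dots, \lambda_n$ are linearly independent.
\item\label{m2} For each $y \in \ZZ_2^r \setminus \{0\}$ there are at least $n/4$ indices $i \in [n]$ with $\langle \lambda_i, y \rangle = 1$.
\end{enumerate}
\end{lem}
\begin{prf}
Choose $R$ uniformly at random. For non-zero $\alpha, y \in \ZZ_2^{n+1}$ we have
\[
\alpha^{\mathrm{t}} K^{\mathrm{t}} R K y = \sum_{(i,j) \in R} (K\alpha)_i (Ky)_j .
\]
Some edge of the graph joins the supports of $K\alpha$ and $Ky$, so this is a uniform bit. A random vector over $\ZZ_2$ is uniform if all its non-zero linear forms are uniform. Hence $\sum_i \alpha_i \lambda_i$ is uniform in $\ZZ_2^r$ for each $\alpha \ne 0$, and $(\langle \lambda_i,y \rangle)_i$ is uniform in $\ZZ_2^{n+1}$ for each non-zero $y \in \ZZ_2^r$.

Thus Part \ref{m1} fails with probability at most $2^{-r} \sum_{j \le k+1} \binom{n+1}{j}$. By Hoeffding's inequality, Part \ref{m2} fails with probability at most $2^r e^{-n/8}$. For small $\beta$ both bounds tend to $0$.
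\end{prf}

The set $R$ is needed only in the analysis. The system $F_n$ does not depend on it.

\subsection{The two distributions}
\label{sec:distributions}

Fix $R$ as in Lemma \ref{lem:matrix}. For $x \in \{0,1\}^n$, let $\vp_x$ extend $\vp_R$ by $u_0 = 1$, and by $u_i = 0$ for all $i \in [n]$ with $x_i = 1$. Call $x$ \textbf{consistent} if $\vp_x$ extends to a solution of $F_n$, and \textbf{inconsistent} otherwise.

\begin{lem}\label{lem:distributions}
There are $k$-wise independent distributions $\mu$ of density $q$ and $\nu$ of density $1/2$, such that $\mu$ is supported on inconsistent points and $\nu$ on consistent points.
\end{lem}
\begin{prf}
For $\nu$, choose $y \in \ZZ_2^r$ uniformly subject to $\langle \lambda_0,y \rangle = 1$, and let $w_i := 1 \oplus \langle \lambda_i,y \rangle$. Then $y$ witnesses that $w$ is consistent. By Part \ref{m1} of Lemma \ref{lem:matrix}, any $k$ coordinates of $w$ are uniform.

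For $\mu$, let $I := \{x \in \{0,1\}^n : \sum_{i=1}^n x_i \lambda_i = \lambda_0\}$. All $x \in I$ are inconsistent, since the equations $u_i = 0$ for $x_i = 1$ imply $u_0 = 0$. The product distribution conditioned on $I$ is very nearly $k$-wise independent, and we correct it by a polynomial factor (compare \cite{AGM}). We have
\[
2^r \, 1_I(x) = \sum_{y \in \ZZ_2^r} (-1)^{\langle \lambda_0,y \rangle} \prod_{i=1}^n (-1)^{x_i \langle \lambda_i,y \rangle}.
\]
For $x$ from the product distribution of density $q$, and $|S|,|T| \le k$, let $H_{S,T} := \E[2^r 1_I \, \chi_S \chi_T]$. The term $y = 0$ contributes the identity matrix. For $y \ne 0$, at least $n/4 - 2k \ge n/8$ indices $i \notin S \cup T$ have $\langle \lambda_i,y \rangle = 1$. Each of them yields a factor $1-2q$, while $\E|\chi_S\chi_T| \le 1$. So each entry of $H - \mathrm{Id}$ is in absolute value at most
\[
2^r (1-2q)^{n/8} \le (2/e)^{qn/4} =: \zeta .
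\]

Let $\Lambda := \sum_{j \le k} \binom nj$ be the order of $H$. For small $\beta$ we have $2\zeta\Lambda^2 q^{-k/2} \le 1$. In particular $H - \mathrm{Id}$ has absolute row sums at most $\zeta\Lambda \le 1/2$. So for the unit vector $e_{\emptyset}$ the system $Hp = e_{\emptyset}$ has a solution with $\norm{p - e_{\emptyset}}_{\infty} \le 2\zeta\Lambda$. Since $|\chi_S| \le q^{-k/2}$, the polynomial $P := \sum_{|S| \le k} p_S \chi_S$ fulfils $|P - 1| \le 1$ everywhere.

Let $\mu$ have density $2^r 1_I P \ge 0$ with respect to the product distribution. The equations $Hp = e_{\emptyset}$ say that $\mu$ has total mass $1$, and that $\E_{\mu}\chi_S = 0$ for $1 \le |S| \le k$.
\end{prf}

\section{No subexponential UR-representations for XOR-clause-sets}
\label{sec:main}

We can now strengthen Theorem 11.2 and Corollary 11.3 of \cite{GK}.

\begin{thm}\label{thm:main}
There are a constant $\eta > 0$ and satisfiable XOR-clause-sets $F_n$, computable in time polynomial in $n$, with clauses of length at most $3$ and with $\ell(F_n) = \Theta(n)$, such that the following holds for all sufficiently large $n$ and all $t \ge 1$. Every CNF-representation $F'$ of $F_n$ with $\awid^{\var(F_n)}(F') \le t$ has
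\[
\ell(F') \ge 2^{\eta n / t}.
\]
In particular, every UR-representation and every GAC-representation of $F_n$ has size $2^{\Omega(\ell(F_n))}$.
\end{thm}
\begin{prf}
Take $F_n$ from Definition \ref{def:Fn}, and consider the circuit of size $\ell(F')^{O(t)}$ given by Lemma \ref{lem:simulation}. Feed $x_i$ into the input for the literal $\overline{u_i}$, for $i \in [n]$. Set the inputs for $u_0$ and for the literals made true by $\vp_R$ to $1$, and all other inputs to $0$. The resulting monotone circuit accepts exactly the inconsistent $x \in \{0,1\}^n$. By Lemma \ref{lem:distributions} and Theorem \ref{thm:kwise} it has at least $2^{\gamma k}$ gates, where $k = \lfloor \beta n \rfloor$.
\end{prf}

By \cite[Theorem 12.1]{GK}, every satisfiable XOR-clause-set $F$ has a forcing representation, and thus a GAC- and UR-representation, of size $2^{c(F)} \cdot \ell(F)^{O(1)}$. Since $c(F) \le \ell(F) + 1$, we obtain:

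\begin{corol}\label{cor:sharp}
Over the satisfiable XOR-clause-sets of length at most $\ell$, the worst-case size of a smallest UR-representation is $2^{\Theta(\ell)}$. The same holds for GAC-representations and for forcing representations. No upper bound of the form $2^{o(c(F))} \cdot \ell(F)^{O(1)}$ or $2^{o(n(F))} \cdot \ell(F)^{O(1)}$ is possible.
\end{corol}

We conclude with the consequence for circuit complexity. Let $g_n$ have one input for each literal over $\var(F_n)$. For a set $S$ of such literals let $g_n(S) = 1$ iff $F_n$ together with the equations $l = 1$ for $l \in S$ is unsatisfiable.

\begin{corol}\label{cor:circuits}
The monotone function $g_n$ has $\Theta(n)$ inputs, is computable in polynomial time, and has a monotone span program over $\ZZ_2$ with one row per input. Every monotone circuit for $g_n$ has $2^{\Omega(n)}$ gates.
\end{corol}
\begin{prf}
Gaussian elimination computes $g_n$. For the span program, the row for a literal $l$ is the equation $l = 1$, and the target is the equation $0 = 1$, both taken modulo the span of the equations of $F_n$. For the lower bound, substitute inputs as in the proof of Theorem \ref{thm:main}.
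\end{prf}

\section{Conclusion and open problems}
\label{sec:open}

For general systems of XOR-constraints, adding all derived equations is optimal up to a constant factor in the exponent, even if each equation has at most three variables. The reason is a property of monotone circuits which does not mention linear algebra: separating $k$-wise independent distributions against the direction of their densities takes size $2^{\Omega(k)}$.

Our constants are very small, and we did not try to optimise them. Three questions remain.
\begin{enumerate}
\item What is the least $\alpha$ such that all systems of $m$ equations have UR-representations of size $2^{(\alpha + o(1)) m} \cdot \ell(F)^{O(1)}$? We only know $0 < \alpha \le 1$.
\item Does Theorem \ref{thm:kwise} hold for any two constant densities $0 < p < p' < 1$? The proof of Lemma \ref{lem:constants} needs them to be far apart.
\item Is the dependence on $t$ in Theorem \ref{thm:main} sharp? That is, does relative asymmetric width $t$ always allow representations of size $2^{O(c(F)/t)} \cdot \ell(F)^{O(1)}$?
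\end{enumerate}

\appendix

\section{Proof of Lemma \ref{lem:hyper}}
\label{sec:app}

We first recall that for $s \ge 2$, $\alpha \in \mathbb{R}$ and a random variable $\xi$ of mean $0$,
\begin{equation}\label{eq:twopoint}
\norm{\alpha + \xi}_s^2 \le \alpha^2 + (s-1)\norm{\xi}_s^2 .
\end{equation}
This is clear for $\alpha = 0$. Otherwise let $G(u) := \E|\alpha + u\xi|^s > 0$ and $\phi := G^{2/s}$. Then $\phi'(0) = 0$. Using $2/s \le 1$ and H\"older's inequality,
\[
\phi'' \le \tfrac2s\, G^{2/s-1} G'' = 2(s-1)\, G^{2/s-1}\, \E[\,|\alpha + u\xi|^{s-2}\xi^2] \le 2(s-1)\norm{\xi}_s^2 .
\]
Integrating twice gives \eqref{eq:twopoint}, and thus the lemma for $n = 1$.

For the induction step choose an orthonormal basis $1 = \psi_0, \psi_1, \dots$ for the functions of $U_n$. Write $\Psi = \sum_j \Psi^j(U_1,\dots,U_{n-1})\, \psi_j(U_n)$, and let $P_j := \E[\Psi^j \mid V_1,\dots,V_{n-1}]$. For fixed $V_1,\dots,V_{n-1}$, the case $n=1$ gives
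\[
\E_{V_n} \big|\E[\Psi \mid V]\big|^s \le \Big( P_0^2 + \rho^2 \sum_{j \ge 1} P_j^2 \Big)^{s/2}.
\]
Taking expectations and applying the triangle inequality for the $(s/2)$-norm, we get
\[
\norm{\E[\Psi \mid V]}_s^2 \le \norm{P_0}_s^2 + \rho^2 \sum_{j \ge 1} \norm{P_j}_s^2 .
\]
By the induction hypothesis, the first term is at most $\sum_{S \not\ni n} \rho^{2|S|}\norm{\Psi_S}_2^2$, and the second is at most $\sum_{S \ni n} \rho^{2|S|}\norm{\Psi_S}_2^2$. \hfill$\square$

\end{document}
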